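# Energy Spectra Determine Polygon Billiards and Their Periods Up to Finitely Many Possibilities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Giller (arXiv:2202.10398) argued that the energy spectrum of a rational billiard (RB) is determined by the periods of its multi-torus. We prove the converse up to a finite ambiguity, which cannot be removed, and we do not need rationality. Only finitely many non-congruent polygon billiards (PB) can have the same Dirichlet or the same Neumann spectrum. No assumption is made on their angles, their numbers of sides or their holes. The same holds for closed flat surfaces with conical points. We first find, to all orders, the contribution to the wave trace of a closed orbit with any number of diffractions. We then continue these contributions analytically in the length variable down to zero length. There the orbit running to and fro along a diagonal produces a pole which can be cancelled only by orbits built of at least three diagonals that are no longer than it. It follows that the length of every diagonal is a positive dyadic combination of singular times of the wave trace.

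## 1. Introduction

Classical motion in a rational billiard takes place on a multi-torus of genus $g$ [2], which has $2g$ independent periods. The main conclusion of Giller [1] is that these periods determine the stationary states and their energies. His quantization conditions are built on periodic orbit channels (POCs), the cylinders filled by parallel periodic orbits. They do not say how much of the periods is retained by the energies. This question is answered here, for all polygon billiards.

By a PB we mean a bounded connected plane domain whose boundary consists of finitely many disjoint simple closed polygonal lines. By a flat surface we mean a closed connected oriented surface glued from Euclidean triangles, with the Friedrichs Laplacian $\Delta\ge0$. Spectra are counted with multiplicities.

**Theorem 1.** *Only finitely many non-congruent PB have a given Dirichlet spectrum, and only finitely many have a given Neumann spectrum. Only finitely many non-isometric flat surfaces have a given spectrum.*

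In particular, a continuous isospectral deformation of a PB is trivial, and the spectrum of an RB leaves finitely many possibilities for its periods. Uniqueness is false even for RB, by the examples of Gordon, Webb and Wolpert [3].

Let us recall what was known. Isospectral sets are finite for hyperbolic surfaces [4] and compact for smooth plane domains [5]. Among polygons, the spectrum distinguishes the members of some small families: triangles [6], parallelograms [7] and non-obtuse trapezoids [8]. It also singles out the regular $n$-gon [7]. For the Steklov problem, finiteness is known for almost all convex polygons [9]. To our knowledge, finiteness for the Laplacian was not known for general $n$-gons, even convex or rational ones.

The natural tool is the wave trace $T(t)=\sum_j e^{-it\sqrt{\lambda_j}}$. Its leading singularities were computed by Hillairet [10] for regular POCs and regular diffractive orbits, by Ford and Wunsch [11] on conic manifolds, and by Ford, Hassell and Hillairet [12] for orbits with two geometric diffractions, that is, diffractions along a shadow boundary. See also [13]. The authors of [12] announced sequels on arbitrary orbits and on isospectral compactness, which we have not seen.

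The obstacle is cancellation between orbits of equal length. In smooth domains it can occur to any finite order [14]. For polygons, Giraud [15] observed that isospectral RB can have diagonals of different lengths. We show that cancellation is nevertheless limited.

Two copies of a PB glued along the boundary form a flat surface $X$ with a reflection $\iota$. A vertex of $X$ is *diffractive* unless its total angle is $2\pi/m$ with $m$ an integer. A geodesic has a unique straight continuation through a non-diffractive vertex. A *diagonal* is an oriented geodesic joining two diffractive vertices and meeting no diffractive vertex in between. POCs are taken on $X$, are oriented, and may be traversed several times.

**Theorem 2.** *Let $\mathcal L$ be the set of positive singular times of the wave trace of a flat surface, or of the Dirichlet or Neumann wave trace of a PB.*

1. *The period of every POC belongs to $\mathcal L$.*
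2. *If $\ell$ is the length of a diagonal, then either $2\ell\in\mathcal L$, or $2\ell=\ell_1+\dots+\ell_n$ with $n\ge3$, where the $\ell_j\le\ell$ are lengths of diagonals.*

The integrals used below are of the kind found for multiple diffraction by Šťovíček and by Hannay and Thain [16]. The idea of continuing a semiclassical expansion in the length variable goes back to Balian and Bloch; see also Berry and Howls [17]. What is new is the pole at zero length and its use.

The paper is organized as follows. Sec. 2 describes propagation along broken geodesics. Sec. 3 gives the trace formula and proves Theorem 2(1). Sec. 4 proves Theorem 2(2). Sec. 5 proves Theorem 1 and returns to the periods of RB. Sec. 6 discusses the results. Two technical proofs are given in Appendices A and B.

## 2. Waves along broken geodesics

Let $\Sigma\subset X$ be a finite non-empty set of vertices containing all conical points. It may also contain marked regular points. A *saddle connection* is an oriented geodesic segment between vertices with no vertex inside. Only finitely many are shorter than a given bound. A *broken geodesic* may leave a vertex in any direction.

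Put $U(t)=e^{-it\sqrt\Delta}$, and let $U_0(t)$ be the same group in the plane. The sign $\equiv$ between operators or traces means equality up to smooth kernels or functions.

### 2.1 The scattering kernel of a vertex

For a vertex of total angle $\alpha$ put

$$
s_\alpha(\theta)=\frac1\alpha\sum_{\nu\in\frac{2\pi}{\alpha}\mathbb Z}e^{-i\pi|\nu|+i\nu\theta}
=\frac{i}{2\alpha}\left[\cot\frac{\pi(\theta-\pi+i0)}{\alpha}-\cot\frac{\pi(\theta+\pi-i0)}{\alpha}\right].\tag{1}
$$

This distribution is even. Near $\tau=0$, the kernel $s_\alpha(\theta+\tau)$ is a smooth function, plus $\Pi_+$ if $\theta\equiv\pi$, plus $\Pi_-$ if $\theta\equiv-\pi\pmod\alpha$. Here

$$
\Pi_\pm(\tau)=\pm\frac{i}{2\pi(\tau\pm i0)},\qquad \Pi_++\Pi_-=\delta .
$$

The two poles coincide only at non-diffractive vertices, where $s_\alpha$ is the periodic delta function at $\pi$.

### 2.2 The propagator

In the plane write the momentum as $\xi=k\omega$ with $\omega=(\cos\psi,\sin\psi)$. We use two operators that commute with $U_0$ and act, for each $k$, on functions of $\psi$:

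- $E_\ell$ is multiplication by $e^{ik\ell\cos\psi}$. It moves the origin by $\ell$ along the $x_1$-axis.
- $S$ has the kernel $s_\alpha(\theta+\psi-\psi')$, cut off smoothly to small $\psi,\psi'$. It is attached to a vertex of a broken geodesic, and $\theta$ is the angle from the reversed incoming segment to the outgoing one.

Each segment is described in Cartesian coordinates whose positive $x_1$-direction runs along it.

**Lemma 1.** *Let $z,z'$ be unit covectors over $X\setminus\Sigma$ and let $t_0>0$. If pseudodifferential operators $B,B'$ are microsupported close enough to $z,z'$, then for $t$ near $t_0$*

$$
B'U(t)B\equiv\sum B'U_0(t)MB .
$$

*The sum runs over the finitely many broken geodesics of length $t_0$ from $z$ to $z'$. The operator $M$ is the ordered product of the operators $S$ of the vertices and of the operators $E_\ell$ moving the origin between them.*

The proof is in App. A.

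### 2.3 Reduction to the space of lines

Label an oriented line by its direction $\psi$ and its impact parameter $b=x\times\omega$. With $1/k$ as the Planck constant, $b$ is dual to $\psi$. The operators above propagate wave front sets as follows:

- $E_\ell$ sends $(\psi,b)$ to $(\psi,b-\ell\sin\psi)$.
- A smooth kernel only connects points with $b=0$.
- $\Pi_\pm$ connects points with $b=0$, and otherwise is the identity on $\pm b>0$ and zero on $\pm b<0$.

Let $B$ be a pseudodifferential operator in the plane with symbol $a$ compactly supported in $x$, and let $\hat B(\xi,\xi')$ be its kernel in momentum space. Then

$$
\operatorname{Tr}\big(U_0(t)MB\big)=\int_0^\infty e^{-ikt}\operatorname{tr}\big(M\,B(k)\big)\,dk,\qquad B(k)(\psi,\psi')=k\hat B(k\omega,k\omega').\tag{2}
$$

Explicitly,

$$
B(k)(\psi,\psi')=\frac{k}{2\pi}\int e^{2ikb\sin\frac{\psi-\psi'}2}\left[\frac1{2\pi}\int a(x,k\omega')\,ds\right]db,\tag{3}
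$$

where the inner integral is over the line $(\frac{\psi+\psi'}2,b)$. Thus $B(k)$ is a semiclassical pseudodifferential operator in $\psi$. Its full symbol near $(\psi,b)$ depends only on $a$ near the corresponding line.

## 3. Contributions of POCs and closed chains to the wave trace

For $\sigma=1$ or $\sigma=\iota$ put $T_\sigma(t)=\operatorname{Tr}(\sigma^*U(t))$. The wave trace of $X$ is $T_1$. Those of the PB are $\frac12(T_1-T_\iota)$ for the Dirichlet and $\frac12(T_1+T_\iota)$ for the Neumann condition.

### 3.1 The integral of a closed chain

A *closed chain* is a sequence $c=(e_1,\dots,e_n)$ of diagonals in which $e_{j+1}$ starts where $e_j$ ends, with $e_{n+1}=\sigma e_1$. We call it *even* if $\sigma=1$ and *odd* if $\sigma=\iota$. Let $\ell_j$ be the length of $e_j$, let $L=\sum\ell_j$, and let $\alpha_j,\theta_j$ be the angles at the end of $e_j$. Put

$$
\omega_c=\prod_{j=1}^n s_{\alpha_j}(\theta_j+\tau_j)\,d\psi_1\cdots d\psi_n,\qquad \tau_j=\psi_{j+1}-\psi_j,\qquad f=\sum_j\ell_j\cos\psi_j,\tag{4}
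$$

with $\psi_{n+1}=\psi_1$ for even and $\psi_{n+1}=-\psi_1$ for odd chains.

Let $J$ be the set of $j$ whose factor has a pole at $\tau_j=0$, and let $\epsilon_j=\pm1$ be the sign of its $i0$. Near $\psi=0$ the product (4) is defined as a boundary value from $\psi+i0v$, provided some real vector $v$ satisfies $\epsilon_j\tau_j(v)>0$ for all $j\in J$.

For odd chains the linear forms $\tau_j$ are independent. For even chains their only relation is $\sum\tau_j=0$. So $v$ exists unless $c$ is even and all its factors have poles of the same sign. In that case the lines parallel to $c$ on one side close up, and $c$ bounds a POC of period $L$.

When $v$ exists, put

$$
I_c(k)=\int\chi\, e^{ikf}\omega_c,\qquad A_c(R)=\int_{f\ge R}\omega_c ,
$$

where $\chi$ is a cutoff equal to 1 near $\psi=0$, and $R<L$ is close to $L$. Substitute

$$
\psi_j=2\arcsin(\rho y_j),\qquad R=L(1-2\rho^2).
$$

The region $f\ge R$ becomes the fixed ellipsoid $\mathcal D=\{\sum\ell_jy_j^2\le L\}$, and

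$$
A_c(R)=\langle u,h_\rho\rangle,\qquad u=1_{\mathcal D}\prod_{j\in J}\big(\tau_j(y)+i\epsilon_j0\big)^{-1},\tag{5}
$$

$$
h_\rho(y)=\prod_{j\in J}\tau_j(y)\ \prod_{j=1}^n s_{\alpha_j}\big(\theta_j+\tau_j(\psi)\big)\frac{d\psi_j}{dy_j}.
$$

The distribution $u$ is well defined at $\partial\mathcal D$. Indeed, the forms $\tau_j$ vanishing at a boundary point annihilate the radial direction, which is transversal to $\partial\mathcal D$.

The function $h_\rho$ is smooth in $y$ and holomorphic in $\rho$ near $0$. Hence $A_c$ is a convergent series, and its Fourier transform gives the expansion of $I_c$:

$$
A_c(R)=\sum_{m\ge0}a_m(L-R)^{m/2},\qquad I_c(k)\sim e^{ikL}\sum_{m\ge0}a_m\,\Gamma\!\left(1+\tfrac m2\right)(ik)^{-m/2}.\tag{6}
$$

The same substitution gives such an asymptotic expansion, and in particular the bound $O(1)$, for any smooth amplitude multiplying the poles.

### 3.2 The trace formula

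**Proposition 1.** *Near any $L>0$ we have $T_\sigma(t)\equiv\int_1^\infty e^{-ikt}d_\sigma(k)\,dk$, where $e^{-ikL}d_\sigma$ has an asymptotic expansion in powers of $k^{-1/2}$. Moreover $d_\iota=O(1)$ and*

$$
d_1(k)=\frac{e^{i(kL-\pi/4)}}{(2\pi)^{3/2}}\sqrt{\frac kL}\sum_{\text{POCs of period }L}\operatorname{Area}\;+O(1).\tag{7}
$$

*If $\sigma=\iota$, or if there is no POC of period $L$, then*

$$
d_\sigma(k)=\frac1{2\pi i}\frac{d}{dk}\sum_c\frac{I_c(k)}{n_c}+C_\sigma e^{ikL}+O(k^{-\infty}).\tag{8}
$$

*Here $c$ runs over the closed chains of length $L$ and of the given parity, $n_c$ is the number of diagonals of $c$, $C_\iota$ is a constant, and $C_1=0$.*

*Proof.* Only finitely many geodesics avoiding $\Sigma$ go from a covector $z$ to $\iota z$ in time $L$, since each is the middle line of a POC of period $2L$. We mark a point on each, together with its mirror image, and add these points to $\Sigma$.

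**Step 1. Removing the vertices from the trace.** Let $V$ be a smooth vector field on $X\setminus\Sigma$ equal to $r\partial_r$ near each vertex. Put

$$
Q=\Delta-\tfrac12[\Delta,V].
$$

Since $[\Delta,r\partial_r]=2\Delta$, the operator $Q$ vanishes near $\Sigma$.

If $\phi$ is an eigenfunction, its Bessel expansion at the vertices shows that $V\phi$ lies in the domain of $\Delta$. So $[\Delta,V]$ has zero matrix elements within each eigenspace, and

$$
-T_\sigma''(t)=\operatorname{Tr}\big(\sigma^*U(t)Q\big).
$$

On unit covectors the principal symbol of $Q$ is $q=1-\partial_s(V\cdot\omega)$, where $s$ is arc length along the geodesic. Its mean on every closed geodesic is 1.

For each saddle connection $e$ on a broken geodesic of length $L$ closed by $\sigma$, choose a pseudodifferential cutoff $C_e$. It is to be microlocally the identity near the lift of $e$ over $\operatorname{supp}Q$, and supported in a thin neighbourhood of this lift. These neighbourhoods can be taken disjoint. By Lemma 1 and a partition of unity along $e$,

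$$
\operatorname{Tr}\big(\sigma^*U(t)QC_e\big)\equiv\sum\operatorname{Tr}\big(U_0(t)M\,QC_e\big),\qquad M=F_\sigma S_nE_{\ell_n}\cdots S_1E_{\ell_1}.\tag{9}
$$

The sum is over the closed sequences of saddle connections of length $L$ beginning with $e$. Also $F_1=1$, and $F_\iota$ is the flip $\psi\mapsto-\psi$.

**Step 2. The weight of a segment.** Put $B=QC_e$ and place $e$ on $[0,\ell_1]\times\{0\}$. Then $Q=\frac12[\Delta,W]$ with $W=x\cdot\nabla-V$. This field is zero near the start of $e$ and equals $\ell_1\partial_1$ near its end. Extend it by these two values along the axis. Near the axis we then have

$$
W=\ell_1H(x_1)\partial_1+W_0,
$$

where $H$ is a smooth step from 0 to 1 and $W_0$ has compact support.

The momentum kernel of $[\Delta,W_0]$ has the factor $|\xi|^2-|\xi'|^2$, so it contributes nothing to $B(k)$. The momentum kernel of $\frac12[\Delta,H]\partial_1$ is

$$
\frac1{4\pi}(\xi_1+\xi_1')\,\xi_1'\,\widehat{H'}(\xi_1-\xi_1')\,\delta(\xi_2-\xi_2'),\qquad \widehat{H'}(0)=1 .
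$$

By (2) and (3), therefore,

$$
k^{-2}B(k)=\frac{\ell_1}{2\pi}\cos\psi\quad\text{microlocally near }(\psi,b)=(0,0),\text{ to all orders.}\tag{10}
$$

**Step 3. Isolated terms.** Expand each $S_j$ in (9) into $\Pi_+$, $\Pi_-$ and its smooth part. Call a resulting term *one-sided* if $\sigma=1$ and all its factors are $\Pi_+$, or all are $\Pi_-$. There is one such term for each side on which the sequence bounds a POC of period $L$.

In a one-sided term write $\Pi_\pm=1-\Pi_\mp$ in all factors but the last. Apart from the cutoffs in $\psi$, this gives $\Pi_\pm E_L$ plus terms containing both signs. Call all terms other than these $\Pi_\pm E_L$ *isolated*.

An isolated term has just one closed trajectory under the rules of Sec. 2.3, namely $(0,0)$:

- A trajectory leaving a vertex with $b=0$ and $\psi\ne0$ has growing $|b|$ and cannot close. So if $b=0$ at one vertex, then $\psi=b=0$ throughout.
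- If $b\ne0$ at all vertices, closing up forces $\psi=0$ and constant $b$. This is impossible with a flip, with a smooth factor, or with both signs.

Large $|b|$ contributes $O(k^{-\infty})$ for the same reason, because the factors $E_{\ell_j}$ cannot then change the sign of $b$.

We may thus use (10) in the trace of an isolated term. The trace is the boundary value described in Sec. 3.1, as is seen by replacing each $i\epsilon_j0$ by $i\delta\tau_j(v)$ and letting $\delta\downarrow0$. Hence it contributes $O(1)$ to $d_\sigma$, with an expansion of the form (6).

**Step 4. The POCs.** The remaining contributions come from $Q(1-\sum C_e)$ and from the terms $\Pi_\pm E_L$. They occur only for $\sigma=1$.

In the first, only geodesics avoiding $\Sigma$ close up, and $M=E_L$. In the second, the diagonal of the kernel of $B(k)\Pi_\pm$ is $k/2\pi$ times the integral of the symbol of $B(k)$ over $\pm b>0$.

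In both cases, stationary phase in $\int e^{ikL\cos\psi}\cdots d\psi$ gives a full expansion. Its leading term is the prefactor in (7) times the integral of the cut-off symbol $q$ over the relevant part of a POC. The parts add up to the integral of $q$ over all POCs of period $L$, which is their total area. This proves (7).

**Step 5. Summation.** Under the hypothesis of (8) there are no one-sided terms. At a non-diffractive vertex the kernel is either zero or $\delta(\tau)$. Integrating these delta functions joins saddle connections into diagonals and adds their weights (10). A closed chain therefore contributes

$$
\frac1{2\pi}\int\chi\,\ell_1\cos\psi_1\,e^{ikf}\omega_c .
$$

Averaging over the cyclic shifts $(e_1,\dots,e_n)\mapsto(e_2,\dots,e_n,\sigma e_1)$ replaces $\ell_1\cos\psi_1$ by $f/n$. For odd chains this uses the evenness of $s_\alpha$.

A closed sequence with no diffractive vertex is necessarily odd, since an even one would bound a POC. It gives a multiple of $\int\cos\psi\,\delta(2\psi)e^{ikL\cos\psi}d\psi=\frac12e^{ikL}$. This proves (8). ∎

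The coefficient in (7) is non-zero whenever there is a POC of period $L$, and $d_\iota=O(1)$. This proves Theorem 2(1). The proof also shows that $\mathcal L$ has no finite accumulation point, since there are finitely many closed orbit lengths below any bound.

As a check, take $n=2$ with poles of opposite signs. Then (8) gives the leading singularity $\sqrt{\ell_1\ell_2}\,[4i\pi^2(t-L-i0)]^{-1}$, which is the formula at the opening of [12].

## 4. Continuation of the chain contributions to zero length

For a function $\Phi(\psi)$ write $A_c[\Phi](R)=\int_{f\ge R}\Phi\,\omega_c$. We shall let $R$ tend to zero along the ray

$$
R=\varepsilon e^{-i\pi/4},\qquad\varepsilon\downarrow0 .
$$

Call a function *tame* if it is $O(|\log\varepsilon|^N)$ on this ray for some $N$.

A *polar line* of an even chain is a set $\{\tau_j=\beta_j\text{ for all }j\}$, where $\beta_j\in[-2\pi,2\pi]$ is a pole of $s_{\alpha_j}(\theta_j+\cdot)$ and $\sum\beta_j=0$. A chain has finitely many polar lines.

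**Lemma 2.** *For entire $\Phi$, the function $A_c[\Phi]$ continues holomorphically to $\operatorname{Im}R<0$. It is tame if $c$ is odd, or if $c$ is even and $\Phi$ vanishes on all its polar lines.*

*The same holds for $\int_{f\ge R}G(\psi_2-\psi_1)\,d\psi_1d\psi_2$, if $G$ is meromorphic with only real poles, and those in $[-2\pi,2\pi]$ are simple and different from $0$.*

The proof is in App. B.

### 4.1 Removing polar lines

For an even chain put $g=\sum\ell_j\sin\psi_j$ and $w=f^2+g^2$. For real $\psi$ we have

$$
w=\Big|\sum\ell_je^{i\psi_j}\Big|^2 .\tag{11}
$$

The function $w$ depends only on the $\tau_j$, so it is constant on each polar line. Define an operator that does not depend on the chain:

$$
(\mathcal BA)(R)=R^2A(R)+\int_R^L(4x-R)A(x)\,dx .
$$

**Lemma 3.** *For every even chain and every polynomial $p$ we have $A_c[p(w)]=p(\mathcal B)A_c$.*

*Proof.* The field $\partial=\sum\partial/\partial\psi_j$ annihilates $\omega=p(w)\omega_c$, while $\partial f=-g$ and $\partial g=f$. Let $\varphi$ be smooth and vanish below some point close to $L$. From $\int\partial\big(g\varphi(f)\big)\,\omega=0$ we get

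$$
\int w\,\varphi'(f)\,\omega=\int\big(f^2\varphi'(f)+f\varphi(f)\big)\,\omega .
$$

Let $\varphi(f)$ tend to $(f-R)_+$. The left side becomes $A_c[wp(w)]$. The right side becomes $\int_{f\ge R}(2f^2-Rf)\,\omega$, which equals $\mathcal BA_c[p(w)]$ after integration by parts in the variable $f$. Induction on the degree completes the proof. ∎

The functions $A_c$ are bounded near $L$, and powers of $\log\varepsilon$ are integrable. Hence $\mathcal B$ preserves tameness for them and for their images under $\mathcal B$.

### 4.2 Proof of Theorem 2(2)

Put $L=2\ell$ and suppose that both alternatives fail. By Theorem 2(1) there is no POC of period $L$, so (8) applies. Put $\mathcal A_\sigma=\sum_cA_c/n_c$.

The wave trace is smooth near $L$, so its expansion there vanishes. By (6) and (8), $\mathcal A_1\mp\mathcal A_\iota$ is constant for a PB, and $\mathcal A_1=0$ for a flat surface. By Lemma 2, $\mathcal A_\iota$ is tame. Therefore

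$$
p(\mathcal B)\mathcal A_1\ \text{ is tame for every polynomial }p.\tag{12}
$$

Choose $p$ with $p(0)=1$ which vanishes at $L^2$ and at every non-zero value of $w$ on a polar line of an even chain of length $L$. Since the second alternative fails, these chains are of two kinds.

**Chains containing a diagonal longer than $\ell$.** This diagonal is longer than all the others together. By (11) and the triangle inequality, $w>0$ on every polar line. So $A_c[p(w)]$ is tame by Lemma 2.

**Chains of two diagonals of length $\ell$.** Put $\tau=\psi_2-\psi_1$ and $\mu=\frac12(\psi_1+\psi_2)$. Then

$$
f=L\cos\tfrac\tau2\cos\mu,\qquad w=L^2\cos^2\tfrac\tau2 .
$$

The sum of the forms $\omega_c$ is $G(\tau)\,d\tau\,d\mu$, where

$$
G(\tau)=\sum_{(e_1,e_2)}s_{\alpha_1}(\theta_1+\tau)\,s_{\alpha_2}(\theta_2-\tau).
$$

Write $[\cdot]$ for the indicator of a congruence modulo the angle of the vertex concerned. By (1), the coefficient of $(\tau\mp\pi)^{-2}$ in $G$ is

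$$
\kappa_\pm=-\frac1{4\pi^2}\sum_{(e_1,e_2)}\big([\theta_1\equiv0]-[\theta_1\equiv\mp2\pi]\big)\big([\theta_2\equiv0]-[\theta_2\equiv\pm2\pi]\big).\tag{13}
$$

Each of the conditions $\theta_1\equiv0$ and $\theta_2\equiv0$ says that $e_2$ is $e_1$ reversed. For such a pair the summand is 1, because $2\pi\not\equiv0$ at a diffractive vertex. For any other pair the summand is 0 or 1. There is at least one diagonal of length $\ell$, so

$$
\kappa=\tfrac12(\kappa_++\kappa_-)<0 .
$$

The factor $p(w)$ vanishes to second order at $\tau=0$ and removes any singularity there. It also vanishes at every double pole in $[-2\pi,2\pi]$ other than $\pm\pi$, where it equals 1. The region of integration is symmetric, so we may replace $G$ by its even part $G_{\rm ev}$. The function

$$
p(w)\,G_{\rm ev}(\tau)-\frac{\kappa}{4\cos^2(\tau/2)}
$$

satisfies the last hypothesis of Lemma 2, and its integral is tame.

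The subtracted term can be integrated directly. Put $r=R/L$, integrate in $\tau$, and substitute $\sin\mu=x\sqrt{1-r^2}$:

$$
\int_{f\ge R}\frac{d\tau\,d\mu}{4\cos^2(\tau/2)}=\frac1r\int_{\cos\mu\ge r}\sqrt{\cos^2\mu-r^2}\,d\mu=\frac{1-r^2}{r}\int_{-1}^1\sqrt{\frac{1-x^2}{1-x^2+r^2x^2}}\;dx .
$$

The last expression continues to the sector $-\pi/4\le\arg r\le0$. There $\operatorname{Re}r^2\ge0$, so the integrand is bounded by 1. By dominated convergence the expression is asymptotic to $2/r$ as $r\to0$.

These chains have $n_c=2$. Adding the two kinds and using Lemma 3, we obtain

$$
p(\mathcal B)\mathcal A_1(R)=\frac{\kappa L}{R}\,\big(1+o(1)\big).
$$

This contradicts (12) and proves Theorem 2. ∎

## 5. Reconstruction of billiards from their spectra

### 5.1 Lengths of diagonals

Let $\langle\mathcal L\rangle$ be the set of finite sums of elements of $\mathcal L$, with repetitions allowed. It has finitely many elements in any bounded interval.

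**Corollary 1.** *Let $\ell^{(1)}<\ell^{(2)}<\dots$ be the distinct lengths of diagonals. Then $2\ell^{(1)}\in\mathcal L$, and $\ell^{(i)}\in2^{-i}\langle\mathcal L\rangle$ for every $i$.*

*Proof.* In the second alternative of Theorem 2(2), at most one $\ell_j$ equals $\ell$, because $n\ge3$. So $\ell$ or $2\ell$ is a sum of strictly shorter lengths of diagonals. This cannot happen for $\ell^{(1)}$. The rest follows by induction. ∎

### 5.2 Proof of Theorem 1

Consider a family of isospectral PB or of isospectral flat surfaces. Its members have the same set $\mathcal L$ and the same area. For PB they also have the same perimeter, by the first two terms of the heat trace [19].

**Members without diffractive vertices.** A PB all of whose angles have the form $\pi/m$ is a rectangle or one of three triangles. Area and perimeter leave finitely many of these.

A flat surface without diffractive vertices is the quotient of a flat torus by a rotation group of order at most 6. By Theorem 2(1), all non-zero vectors of its lattice have lengths in $\mathcal L$. For a reduced basis $v_1,v_2$, the area bounds $|v_1||v_2|$, and $|v_1|\ge\min\mathcal L$. So $|v_1|$, $|v_2|$ and $|v_1-v_2|$ take finitely many values, and there are finitely many such surfaces.

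From now on $X$ has a diffractive vertex. By Corollary 1, every diagonal has length at least $\ell_0=\frac12\min\mathcal L$. All bounds below are uniform in the family.

**Step 1. Every point lies within a bounded distance $D$ of a diffractive vertex.** In a PB, join two points by a straight segment and make detours along the boundary components that it meets. This shows that the perimeter can serve as $D$.

On a flat surface, suppose a point is at distance $d$ from the diffractive vertices. Then there are two disjoint balls of radius $d/4$ in which all cone angles are at most $2\pi$. Each has at most four times the area of the concentric ball of half the radius. The two test functions $(d/4-\operatorname{dist}(\cdot,\text{centre}))_+$ show that the first positive eigenvalue is at most $256/d^2$. So $d$ is bounded.

**Step 2. Unfolding the non-diffractive vertices.** Let these have angles $2\pi/m_o$, and let $m$ be the least common multiple of the $m_o$. Define a homomorphism $H_1(X\setminus\Sigma)\to\mathbb Z/m$ by sending the loop around each such vertex to $m/m_o$. The one relation among the loops around vertices is satisfied by a suitable choice at one diffractive vertex.

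Let $\tilde X$ be a component of the corresponding branched cover. It is regular above the non-diffractive vertices. As its vertices we take the preimages of the diffractive ones. Its saddle connections are then exactly the lifts of diagonals.

Above a vertex with $m_o\ge2$, consider the largest immersed disc centred there and free of vertices. Its radius is at most $D$, and its boundary carries $m_o$ equally spaced vertices. The chord between two neighbours is a saddle connection, so $2D\sin(\pi/m_o)\ge\ell_0$. Thus the $m_o$ are bounded. So are $m$ and the area of $\tilde X$.

**Step 3. Counting diagonals.** The surface $\tilde X$ has a Delaunay triangulation: its edges are saddle connections, and each triangle is inscribed in an immersed disc free of vertices [20]. The sides therefore lie in $[\ell_0,2D]$ and the circumradii are at most $D$. Each triangle has area at least $\ell_0^3/4D$, and the sine of each of its angles is at least $\ell_0/2D$. In particular the number of triangles is bounded.

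A straight segment can cross only boundedly many consecutive edges turning about one vertex. Each time this vertex changes, the segment travels a distance bounded below. So a saddle connection of length at most $2D$ crosses boundedly many edges. It is determined by its initial corner and the edges it crosses. Hence there are at most $N$ such connections, with $N$ uniform.

**Step 4. Conclusion.** By Corollary 1, all edge lengths of the triangulation lie in the finite set

$$
2^{-N}\langle\mathcal L\rangle\cap(0,2D].
$$

Boundedly many triangles with such sides can be glued in only finitely many ways. So there are finitely many $\tilde X$.

The vertex-preserving isometry group of each is finite, since an isometry is determined by its orientation and the image of one saddle connection. Hence there are finitely many quotients $X$. For the same reason each $X$ has finitely many reflections $\iota$. Finally, the intrinsic metric of $X/\iota$ determines the PB up to congruence. ∎

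### 5.3 Periods of rational billiards

Fix the angles and the combinatorial type of a triangulated RB, and a basis of cycles on its multi-torus. The $2g$ periods are the integrals of $dz$ over these cycles. We consider them up to a common rotation.

**Corollary 2.** *The periods determine the Dirichlet and the Neumann spectrum. Either spectrum is compatible with only finitely many period vectors.*

*Proof.* The first statement is the conclusion of [1], and it can be seen directly as follows. Let an edge $e$ of the triangulation join vertices with angles $\vartheta_a$ and $\vartheta_b$. Let $r_a$ and $r_b$ be the rotations of the multi-torus by $2\vartheta_a$ and $2\vartheta_b$ about its ends. They commute, so $(1-r_a)(1-r_b)e$ is a cycle. Its period is

$$
(1-e^{2i\vartheta_a})(1-e^{2i\vartheta_b})\int_e dz .
$$

The first two factors are non-zero. So the periods determine all edges, and hence the billiard.

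The second statement follows from Theorem 1, since each PB has finitely many labelled triangulations by its own vertices. ∎

## 6. Summary and discussion

The following has been shown.

1. Every Dirichlet or Neumann isospectral class of PB is finite, and so is every isospectral class of flat surfaces.
2. For RB, the dependence of the spectrum on the periods considered in [1] is finite-to-one. By [3], isospectral RB need not be congruent.
3. In any PB the spectrum determines the periods of the POCs and, by (7), the total area of the POCs of each period.
4. Twice the length of the shortest diagonal is always a singular time. The length of every diagonal is a positive dyadic combination of singular times.

For PB the proof uses only the area, the perimeter and the set $\mathcal L$. These do not change when finitely many energy levels are altered. So only finitely many PB can have spectra which agree from some level on.

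Two questions remain. Our bound on the size of an isospectral class depends on the class, and we do not know whether a bound in terms of the number of sides exists. We have also not treated the mixed boundary conditions allowed in [1]. There even orbits can carry negative signs, which affects the positivity in (7) and (13).

## Appendix A. Proof of Lemma 1

We use the following known facts [18], in the microlocal form employed in [10, 11]:

- Away from the vertices, $\sqrt\Delta$ is a pseudodifferential operator.
- Singularities of $U(t)\phi$, measured in the domains of the powers of $\Delta$, propagate only along broken geodesics.
- The relation "joined by a broken geodesic of length $t$" is closed.

**One vertex.** On the cone of angle $\alpha$, with polar coordinates $(r,\phi)$, put

$$
e^{\rm in}_{k,\phi_0}=\frac{2\pi}\alpha\sum_{\nu\in\frac{2\pi}\alpha\mathbb Z}e^{-i\pi|\nu|/2}J_{|\nu|}(kr)\,e^{i\nu(\phi-\phi_0)},\qquad e^{\rm out}_{k,\phi_0}=\overline{e^{\rm in}_{k,\phi_0}} .
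$$

By the Hankel inversion formula, scalar products with these functions define two transforms $\mathcal F_{\rm in}$ and $\mathcal F_{\rm out}$ diagonalizing $\Delta$. They are unitary for the measure $k\,dk\,d\phi_0/4\pi^2$. On the angular mode $\nu$ we have $\mathcal F_{\rm out}=e^{-i\pi|\nu|}\mathcal F_{\rm in}$. Hence

$$
U(t)=\mathcal F_{\rm out}^*\,e^{-ikt}\,(s_\alpha*)\,\mathcal F_{\rm in}.\tag{14}
$$

The Sommerfeld–Carslaw representation [21] has the form

$$
e^{\rm in}_{k,\phi_0}=\sum_{j:\,|\phi-\phi_0+j\alpha|<\pi}e^{-ikr\cos(\phi-\phi_0+j\alpha)}+\int_{\mathbb R}e^{ikr\cosh\eta}\,d\mu_{\phi-\phi_0}(\eta),
$$

where the measures $\mu$ have uniformly bounded mass.

A cutoff near an incoming radial covector selects radial frequencies close to $-k$ at energy $k^2$. Up to $O(k^{-\infty})$, it removes the integral and all plane waves except the one with $\phi-\phi_0+j\alpha$ small. So on such a cutoff $\mathcal F_{\rm in}$ agrees with the Fourier transform in the flat chart.

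By complex conjugation the same holds for $\mathcal F_{\rm out}$ near an outgoing radial covector. Thus (14) gives the lemma for one vertex on the cone. By finite propagation speed it also holds on $X$ for short times.

**Several vertices.** The first and last segments of a broken geodesic from $z$ to $z'$ are fixed, and the others are saddle connections. So there are finitely many such geodesics.

Divide $[0,t_0]$ into short steps, so that none of these geodesics is at a vertex at a division time, and each meets at most one vertex per step. At every division time insert small microlocal cutoffs, equal to the identity near the covectors of these geodesics. By the facts above, the complementary terms are smoothing if $B$ and $B'$ have small enough microsupports. So are the products of cutoffs which do not follow one of the geodesics.

In each remaining product, replace every step by its expression in the plane. There $S$ is a superposition of rotations. It either leaves a covector unchanged or, if its line passes through the origin, rotates it about the origin.

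A trajectory deflected from the axis by a small non-zero angle misses all later vertices and cannot end at $z'$. So the axis is the only trajectory from $z$ to $z'$, and the intermediate cutoffs can be removed again. Since $S$ and $E_\ell$ commute with $U_0$, the product becomes $B'U_0(t)MB$. ∎

## Appendix B. Proof of Lemma 2

We use (5), with $h_\rho$ multiplied by $\Phi$. The half-plane $\operatorname{Im}R<0$ corresponds to $\rho$ in the open first quadrant. The derivative of $\psi(y)=2\arcsin(\rho y)$ is

$$
\psi'(y)=2(\rho^{-2}-y^2)^{-1/2},
$$

and for real $y$ it lies in the open first quadrant too.

Now $\tau_j(\psi)$ is $\tau_j(y)$ times a mean value of $\psi'$. So it is non-real unless $\tau_j(y)=0$. All poles of $s_\alpha$ are real. Hence $h_\rho$ is smooth in $y$ and holomorphic in $\rho$, which gives the continuation.

**Polynomial bounds.** Let $R=\varepsilon e^{-i\pi/4}$ and let $y$ be bounded. Then $\operatorname{Im}\rho^{-2}\asymp-\varepsilon$, so

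$$
\operatorname{Im}\psi'\ge c\varepsilon,\qquad|\psi'|\le C\varepsilon^{-1/2}.
$$

Consequently $\tau_j(\psi)$ stays at distance at least $c\varepsilon^{3/2}$ from every non-zero pole. Each derivative of $h_\rho$ is therefore bounded by a power of $1/\varepsilon$.

The points $\psi_j$ lie on a bounded curve $\Gamma$ in the strip $|\operatorname{Re}\psi|<\pi$. Both $\operatorname{Re}\psi$ and $\operatorname{Im}\psi$ increase along $\Gamma$. So its length inside any disc of radius $r$ is at most $4r$.

**Regularization.** Let $u_\delta$ be $u$ with each $i\epsilon_j0$ replaced by $i\delta\tau_j(v)$. For some fixed $M$,

$$
|\langle u-u_\delta,h\rangle|\le C\delta\|h\|_{C^M}.
$$

In the interior of $\mathcal D$ this follows from the standard uniform estimate for boundary values of holomorphic functions of polynomial growth [22], since the $\delta$-derivative can be moved onto $h$. Near a point of $\partial\mathcal D$, take $\sum\ell_jy_j^2$ as a coordinate independent of the forms $\tau_j$ vanishing there, and integrate it out first.

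Choose $\delta$ to be a high power of $\varepsilon$. The error is then $O(1)$, and for some $K$

$$
|A_c[\Phi](R)|\le C+C\int_{\Gamma^n}|\Phi|\prod_{j=1}^n\frac{|d\psi_j|}{d_j}.\tag{15}
$$

Here $d_j$ is the distance from $\tau_j(\psi)$ to the poles of the $j$-th factor in $[-2\pi,2\pi]$, truncated to the interval $[\varepsilon^K,1]$.

**Dyadic decomposition.** Split $\Gamma^n$ into $O(|\log\varepsilon|^n)$ pieces. On each piece, $r_j/2\le d_j\le r_j$ for fixed dyadic numbers $r_j$, and the nearest poles $\beta_j$ are fixed. Let $r_*=r_{j_*}$ be the largest $r_j$.

Start from $\psi_{j_*+1}$ and go once round the chain. For each $j\ne j_*$, the next variable is confined to a disc of radius $Cr_j$ once the previous one is known. So the piece has measure at most $C\prod_{j\ne j_*}r_j$, times the length available to the first variable.

- For an odd chain the linear system $\tau_j=\beta_j$ is invertible. The first variable is thus confined to a disc of radius $Cr_*$, and the piece contributes $O(1)$ to (15).
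- For an even chain the first variable has bounded length available. If $r_*$ is small, then $\sum\tau_j=0$ forces $\sum\beta_j=0$, because the poles form a finite set. The piece then lies within $Cr_*$ of a polar line, so $|\Phi|\le Cr_*$. If $r_*$ is not small, this bound is trivial. Again the piece contributes $O(1)$.

Hence $A_c[\Phi]=O(|\log\varepsilon|^n)$ in both cases.

For the last statement of the lemma no regularization is needed, and there is only one singular factor. For fixed $\psi_1$ its integral along $\Gamma$ is $O(|\log\varepsilon|)$. ∎
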